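\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathcal D}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\la}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}
\title{The nonlinear Schr\"odinger equation with the Anderson Hamiltonian in the full space $\R^3$: all energy-subcritical powers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

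\begin{abstract}
We prove that the defocusing NLS with spatial white noise potential on $\R^3$ is almost surely globally well-posed in a weighted energy space, with unconditional uniqueness, for every power below the quintic one.
\end{abstract}
\tableofcontents

\section{Introduction}

The purpose of this paper is to solve the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
i\partial_tu=Hu+|u|^pu,\qquad x\in\R^3,\quad 0<p<4,
\end{equation}
whose linear part is the Anderson Hamiltonian
\[
H=-\Delta+\xi+\infty .
\]
Here $\xi$ is Gaussian white noise and $\infty$ stands for a renormalization. Functions of finite energy have the form $e^Wv$, where $v\in H^1_{\rm loc}$ and $W$ is a random field of H\"older regularity just below $\frac12$. Our main result is Theorem \ref{main}. Almost surely, every datum of finite energy with an arbitrarily small polynomial moment gives rise to exactly one energy solution. This solution is global, conserves mass and energy, depends continuously on the datum, and is the limit of the solutions of the regularized equations.

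In the plane, Ugurcan \cite{U} constructed $H$ and obtained well-posedness of the NLS for localized data in the domain of the operator. The method of Debussche and Weber \cite{DW}, based on the exponential transform of \cite{HL}, was carried to $\R^2$ in \cite{DM} for small powers and in \cite{DLTV} for all powers. On the three-dimensional torus, see \cite{GUZ,Z} for the local theory of the NLS and \cite{DJZ} for the Hartree equation. Hsu and Labb\'e \cite{HsL} constructed $H$ on $\R^3$. The closest work to ours is that of Mouzard and Zachhuber \cite{MZ}. They construct weighted energy solutions on $\R^2$ and $\R^3$, and prove uniqueness for the NLS on $\R^2$ and for Hartree equations on $\R^3$ with interaction potential in $W^{\beta,1}$, $\beta>\frac12$. Uniqueness for \eqref{nls}, including the cubic case, is left open there. We obtain it in the whole energy-subcritical range. The critical power $p=4$ is not covered.

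The difficulty specific to dimension three is that a wave of frequency $N$ is scattered by the noise after a time of order $1/N$. Comparison with the free flow is limited to such times. It yields at best the estimates of \cite{BGT} for a general compact manifold, which just fail to put an energy solution in $L^2_tL^\infty_x$. To reach all $p<4$ we control the linear flow through almost $N$ collisions.

This is done in Section \ref{sec:H}, where we prove
\[
\|e^{-itH}f\|_{L^p([0,1];L^\infty)}\le N^{1-c}\|f\|_{L^2},\qquad p<4,
\]
for $f$ at energy about $N^2$, on tori of size polynomial in $N$. We switch on the noise as a Brownian motion and follow the resolvent along a characteristic. This technique comes from random matrix theory, see \cite{vSW,YY}. From Black, Drogin and Hern\'andez \cite{BDH1,BDH2} we take two ideas: the noncommutative Khintchine inequality controls the flow up to the first collision, and the resulting Stein--Tomas estimate controls the fluctuations of the resolvent beyond it. In our setting two more points are needed. The drift of the flow is stable because the entrywise square of the resolvent, taken without complex conjugation, stays small as an operator. The gain $N^{-c}$ comes from a refined Stein--Tomas inequality.

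In Section \ref{sec:nls} we deduce that \emph{every} energy solution lies in $L^p_tL^\infty_x$. The nonlinearity does not preserve the form domain, so we use regularity in time in place of regularity in space. Well-posedness then follows by classical arguments.

\medskip\noindent\textbf{Notation.}
The numbers $N,K,\ell,\eta$ and $\varepsilon>0$ are powers of $2$. We write $\jb{f,g}=\int\bar fg$, $\|\cdot\|_r$ for the $L^r$ norm and $\|\cdot\|_{r\to s}$ for operator norms, and omit indices equal to $2$. For an operator $T$ we set $T_a=T\delta_a$, and $T\odot T'$ has the kernel $T(x,y)T'(x,y)$. The Besov--H\"older spaces are $\CC^\alpha$, and $\circ$ is the resonant product \cite{GIP}.

An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(N^{-D})$ for all $D$. We write $X\la Y$ if for every $\zeta>0$ we have $X\le N^\zeta Y$ w.o.p.; for nonrandom quantities this means for all large $N$. Such bounds are made uniform in points of the torus by a union bound over a net of polynomial size.

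\section{Anderson Hamiltonian on the full space $\R^3$}\label{sec:H}

We first define the quadratic form of $H$ and state the results of this section. Let $\rho$ be an even smooth probability density supported in the unit ball, and $\xi_\varepsilon=\rho_\varepsilon*\xi$ for $\varepsilon\le\frac12$. Let $\mathcal K$ be $1/(4\pi|x|)$ times a smooth radial cutoff supported in the unit ball, so that $-\Delta\mathcal K=\delta_0+\varphi$ with $\varphi\in C_c^\infty$. Following \cite{GUZ}, set $W^\varepsilon=W_1+W_2+W_3$, where
\begin{gather*}
W_1=-\mathcal K*\xi_\varepsilon,\qquad W_2=\mathcal K*(|\nabla W_1|^2-c'_\varepsilon),\qquad W_3=2\mathcal K*(\nabla W_1\cdot\nabla W_2),\\
c'_\varepsilon=\mathbb E|\nabla W_1|^2,\qquad c''_\varepsilon=\mathbb E(|\nabla W_2|^2+2\nabla W_1\cdot\nabla W_3).
\end{gather*}
The operator $H^\varepsilon=-\Delta+\xi_\varepsilon+c_\varepsilon'+c_\varepsilon''$ has the form
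\begin{equation}\label{form}
h^\varepsilon(u)=\|D^\varepsilon u\|^2+\jb{e^{2W^\varepsilon}Y^\varepsilon,|e^{-W^\varepsilon}u|^2},\qquad D^\varepsilon u=e^{W^\varepsilon}\nabla(e^{-W^\varepsilon}u),
\end{equation}
where $Y^\varepsilon=\xi_\varepsilon+c_\varepsilon'+c_\varepsilon''-\Delta W^\varepsilon-|\nabla W^\varepsilon|^2$. For $0<\mu<1$, the energy space $\DD^\varepsilon_\mu$ consists of the $u\in e^{W^\varepsilon}H^1_{\rm loc}$ with
\[
\|u\|^2_{\DD^\varepsilon_\mu}=\|D^\varepsilon u\|^2+\|\jb x^\mu u\|^2<\infty .
\]
Compactly supported functions are dense in it.

\begin{theorem}\label{thm:form}
Almost surely, as $\varepsilon\to0$, $W^\varepsilon$ converges locally uniformly and $e^{2W^\varepsilon}Y^\varepsilon$ converges in $\CC^{-3/4}_{\rm loc}$. The definitions above thus extend to $\varepsilon=0$. For all $\mu\in(0,1)$ and $\theta>0$ there is a random $C$ such that, for all $\varepsilon\ge0$,
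\begin{equation}\label{formbound}
\big|h^\varepsilon(u)-\|D^\varepsilon u\|^2\big|\le\theta\|D^\varepsilon u\|^2+C\|\jb x^{\mu/2}u\|^2,\qquad \|u\|_6\le C\|u\|_{\DD_\mu^\varepsilon}.
\end{equation}
\end{theorem}

This is a version of the constructions in \cite{GUZ,MZ}. We drop the index $\varepsilon$ when it is $0$.

For $\ell\ge32$, the restriction of $\xi$ to $[-\ell/2,\ell/2)^3$ is a white noise on $\T_\ell=(\R/\ell\mathbb Z)^3$. The same construction gives semibounded self-adjoint operators $H_\ell^\varepsilon$ and $H_\ell$ on $L^2(\T_\ell)$. Their forms agree with \eqref{form} on functions supported in $|x|\le\ell/4$. The main result of the section is the following.

\begin{theorem}[Strichartz estimate]\label{thm:str}
For $2<p<4$ there is $c>0$ with the following property. Almost surely, for every $B$, all large $N$ and all $N\le\ell\le N^B$,
\[
\|e^{-itH_\ell}f\|_{L^p([0,1];L^\infty)}\le N^{1-c}\|f\|\qquad\text{for all }f\in\ran \mathbf 1_{[N^2,4N^2]}(H_\ell).
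\]
\end{theorem}

\subsection{Renormalization and the form domain}

\begin{definition}
An operator on $L^2(\T_\ell)$ is \emph{$N$-regular} if its form is
\[
\int e^{2w}|\nabla v|^2+\beta\cdot\nabla|v|^2+\beta_0|v|^2,\qquad u=e^wv,\quad v\in H^1,
\]
with real coefficients satisfying
\[
\|w\|_\infty+N^{-1}\|\beta\|_\infty+N^{-2}\|\beta_0\|_\infty\le N^{-1/4},\qquad\|w\|_{\CC^{1/2-\zeta}}\le N^\zeta .
\]
\end{definition}

The parameter $\zeta>0$ is arbitrarily small, and powers of $N^\zeta$ are absorbed in $\la$.

\begin{lemma}\label{lem:reg}
Let $\ell\le N^B$. W.o.p.\ all $H^\varepsilon_\ell$, $\varepsilon\ge0$, are $N$-regular, and
\begin{equation}\label{rate}
\|(H_\ell^\varepsilon+N^2)^{-1}-(H_\ell+N^2)^{-1}\|\le N^C\varepsilon^{c_0}
\end{equation}
with absolute constants $C,c_0>0$. For $\sigma\in[0,1]$, the operator $-\Delta+\sqrt\sigma\xi_\varepsilon+\sigma c_\varepsilon'+\sigma^2c_\varepsilon''$ is also $N$-regular w.o.p.
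\end{lemma}

\begin{proof}
By Lemma \ref{lem:chaos}, the norms of the enhanced noise $\Xi^\varepsilon$ are $\la1$, uniformly in $\varepsilon$. In particular this bounds $W_1\in\CC^{1/2-}$, $W_2\in\CC^{1-}$ and $W_3\in\CC^{3/2-}$. Changing $\xi$ to $\sqrt\sigma\xi$ only multiplies these objects by powers of $\sigma$.

Let $\bar W$ and $\bar W_1$ be the parts of $W^\varepsilon$ and $W_1$ at frequencies $\lesssim N$, and put $w=W^\varepsilon-\bar W$, $w_1=W_1-\bar W_1$. Then $\|w\|_\infty\la N^{-1/2}$ and $\|\nabla\bar W\|_\infty\la N^{1/2}$, and likewise for $w_1,\bar W_1$. Moreover
\begin{equation}\label{localform}
h^\varepsilon(e^wv)=\int e^{2w}|\nabla v-v\nabla\bar W|^2+\jb{Z,|v|^2},\qquad Z=e^{2w}Y^\varepsilon .
\end{equation}
We claim that $\|Z\|_{\CC^{-3/4}}\la N^{1/2}$. Expanding the definition gives
\[
Y^\varepsilon=Y'-2(\nabla w_1\cdot\nabla W_3-\nabla w_1\circ\nabla W_3),\qquad\|Y'\|_{\CC^{0-}}\la N^{1/2}.
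\]
The product $e^{2w}Y'$ is classical. Next, $2e^{2w_1}$ times the bracket is the sum of the two paraproducts of $\nabla e^{2w_1}$ and $\nabla W_3$, which lie in $\CC^{-1/2-}$, and of
\[
\nabla e^{2w_1}\circ\nabla W_3-2e^{2w_1}(\nabla w_1\circ\nabla W_3).
\]
This last term is bounded by paralinearization and the commutator lemma of \cite{GIP}, since the regularities of $e^{2w_1},\nabla w_1,\nabla W_3$ have positive sum. Multiplying by $e^{2(w-w_1)}\in\CC^{1-}$ proves the claim.

Write $Z=(N^2-\Delta)Z'$. Then $\|\nabla Z'\|_\infty\la N^{1/4}$ and $N^2\|Z'\|_\infty\la N^{5/4}$, so \eqref{localform} is $N$-regular. Each step is Lipschitz in $\Xi^\varepsilon$ with a constant $N^C$. Lemma \ref{lem:chaos} with $\zeta=1/100$ therefore shows that $(w,\beta,\beta_0)$ converges in $L^\infty$ at the rate $N^C\varepsilon^{c_0}$. This gives \eqref{rate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:form}]
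By Borel--Cantelli, the bounds just obtained hold almost surely for all large $N$ and $\ell\le N^B$. The convergence follows. For $u$ supported in $|x|\le\ell/4$, they give
\[
N^{1/4}\big|h^\varepsilon(u)-\|D^\varepsilon u\|^2\big|+\|u\|_6^2\lesssim\|D^\varepsilon u\|^2+N^2\|u\|^2 .
\]
Take a smooth partition $\sum\chi_j^2=1$ with $\jb x\sim2^j$ on the support of $\chi_j$. Apply this to $\chi_ju$ with $\ell\sim2^j$ and $N\sim N_12^{j\mu/2}$, where $N_1$ is large. The form $h^\varepsilon(u)-\|D^\varepsilon u\|^2$ is linear in $|u|^2$, so summing over $j$ gives \eqref{formbound}.
\end{proof}

\subsection{Functional inequalities}

For the rest of the section, $N\le\ell\le N^B$ and $\varepsilon=N^{-B_0}$, where $B_0$ is a large absolute integer. Let $A$ be a large absolute constant. Let $P$ be a smooth radial Fourier multiplier equal to $1$ for $|k|\le AN$ and to $0$ for $|k|\ge2AN$, and let $\Pi$ be the sharp projection onto $|k|\le2AN$. Put $\omega(r)=r^{1/2}+Nr$, and let $\Theta$ be the multiplier $1+1/\omega(\varepsilon+1/|k|)$. By concavity of $\omega$,
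\begin{equation}\label{transl}
\|u(\cdot+y)-u\|\lesssim\omega(|y|+\varepsilon)\|\Theta u\|.
\end{equation}

\begin{lemma}\label{lem:R}
Let $H$ be $N$-regular, $R=(H+N^2)^{-1}$ and $R^0=(-\Delta+N^2)^{-1}$. Then $H\ge-N^2/2$, and with absolute $c,\alpha>0$:
\begin{gather}
|R(x,y)|\lesssim|x-y|^{-1}e^{-cN|x-y|},\qquad\|R_a-R_b\|\lesssim|a-b|^\alpha,\label{R1}\\
\|R^{1/2}\|_{2\to4}\lesssim N^{-1/4},\qquad\|R-R^0\|_{4\to4}\lesssim N^{-2-1/8},\label{R2}\\
\|(1-P)R\|_{r\to r}\le\tfrac1{30}N^{-2}\quad(2\le r\le\infty),\label{R3}\\
\|\Theta R\|\la N^{-2},\qquad\|\Theta R_a\|\la1.\label{R4}
\end{gather}
Consequently, for $|z|\le10N^2$ and $u\in L^r$,
\begin{equation}\label{lowpass}
\|u\|_r\lesssim\|Pu\|_r+\|R(H-z)u\|_r .
\end{equation}
\end{lemma}

\begin{proof}
The form of $H+N^2$ at $u=e^wv$ is $(1+O(N^{-1/4}))(\|\nabla v\|^2+N^2\|v\|^2)$. This gives the lower bound, the Sobolev inequality in \eqref{R2}, the case $r=2$ of \eqref{R3}, and $\|R-R^0\|\lesssim N^{-2-1/4}$.

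After rescaling by $N$, the equation for $v$ is a coercive uniformly elliptic equation in divergence form with bounded coefficients. It remains coercive after conjugation by small exponential weights. The Green function bound and the De Giorgi--Nash H\"older estimate for right-hand sides in $L^q$, $q>\frac32$, see \cite{St}, give \eqref{R1} and
\[
\|(1-P)R\|_{\infty\to\infty}\lesssim(A^{-\alpha}+N^{-1/4})N^{-2}.
\]
Interpolation completes \eqref{R2} and \eqref{R3}.

For $N\le K\le1/\varepsilon$, the H\"older bound on $w$ gives
\[
\|\mathbf 1_{|\nabla|\ge K}u\|\la K^{-1/2}\|u\|+K^{-1}\|R^{-1/2}u\|.
\]
For $u=Rf$ this is $\la\omega(1/K)N^{-2}\|f\|$. For $R_a$, cut off smoothly the ball of radius $1/K$ around $a$. The inner piece has norm $\lesssim K^{-1/2}$, and the outer piece has form norm $\lesssim K^{1/2}$ by Caccioppoli's inequality. Hence $\|\mathbf 1_{|\nabla|\ge K}R_a\|\la K^{-1/2}$. Summing over $K$ gives \eqref{R4}.

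Finally, apply $1-P$ to $u=(z+N^2)Ru+R(H-z)u$ and use \eqref{R3} to obtain \eqref{lowpass}.
\end{proof}

Fix an energy $E\in[N^2/8,8N^2]$ and set
\[
\Lambda=|-\Delta-E|+N,\qquad[f]=\|\Lambda^{-1/2}f\|\quad(f\in\ran\Pi).
\]
Let $\ZZ\subset\T_\ell$ be a lattice of mesh $\sim1/N$, fine enough that $\|u\|_\infty\le2\max_\ZZ|u|$ on $\ran\Pi$. The real functions $f_x=N^{-1/2}P\delta_x$ satisfy $[f_x]\la1$.

We use the following refined Stein--Tomas inequality, proved in Appendix \ref{app:ST}.

\begin{lemma}\label{lem:ST}
There is a set $\mathcal A\subset\ran\Pi$ of polynomial cardinality, with $[g]\le1$ for $g\in\mathcal A$, such that for $u\in\ran\Pi$
\[
\|u\|_4\la N^{-1/4}\|\Lambda^{1/2}u\|^{7/8}\max_{g\in\mathcal A}|\jb{g,u}|^{1/8}\le N^{-1/4}\|\Lambda^{1/2}u\| .
\]
\end{lemma}

\subsection{The resolvent flow}

Let $(V_\sigma)_{\sigma\in[0,1]}$ be a cylindrical Brownian motion on $L^2(\T_\ell)$ convolved with $\rho_\varepsilon$. Its covariance is $\sigma Q(a-b)$, where $Q=\rho_\varepsilon*\rho_\varepsilon$. Put
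\[
H(\sigma)=-\Delta+V_\sigma+\sigma c'_\varepsilon+\sigma^2c''_\varepsilon,
\]
so that $H(1)$ has the law of $H^\varepsilon_\ell$. For $1\le\eta\le N^2$ define
\[
\eta_\sigma=\eta+(1-\sigma)\frac{\sqrt E}{4\pi},\qquad z_\sigma=E+i\eta_\sigma,\qquad G=(H(\sigma)-z_\sigma)^{-1},\qquad n=\frac N{\eta_\sigma},\quad\bar n=1+n .
\]
The number $n$ counts the collisions in time $1/\eta_\sigma$. It increases with $\sigma$, and
\begin{equation}\label{intn}
\int_0^\sigma\bar n\,d\sigma'\la1,\qquad\int_0^\sigma n^2\,d\sigma'\lesssim n .
\end{equation}
The kernel of $G$ is symmetric, and $G$ starts from the free resolvent $M=(-\Delta-z_0)^{-1}$. It\^o's formula gives
\begin{equation}\label{ito}
dG=-G\,dV\,G+G\Sigma G\,d\sigma,\qquad\Sigma=Q\odot G-c_\varepsilon'-2\sigma c''_\varepsilon-\frac{i\sqrt E}{4\pi}.
\end{equation}
The quantity we want to control is
\[
\gamma(f)=\im\jb{f,Gf}=\eta_\sigma\|Gf\|^2=\eta_\sigma\|G^*f\|^2 .
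\]

Fix a small $\kappa>0$ and put $L=N^\kappa$. Exponents of $L$ are always absolute constants.

\begin{proposition}\label{prop:flow}
There is an absolute $C_0$ such that w.o.p., for all $\sigma\in[0,1]$:
\begin{enumerate}
\item[(a)] if $LN\le\eta\le N^2$, then $\|\Lambda^{1/2}\Pi G\Pi\Lambda^{1/2}\|<2$;
\item[(b)] if $L^{C_0}\le\eta<LN$, then $\gamma(f_x)<100[f_x]^2$ for all $x\in\ZZ$;
\item[(c)] if $L^{C_0}\le\eta<LN$, then $\|G\odot G\|<n/L$.
\end{enumerate}
\end{proposition}

\begin{proof}
At $\sigma=0$ the norm in (a) is at most $1+1/L$, and $\gamma(f)\le40[f]^2$ for all $f$. We have $\im\sqrt{z_0}\gtrsim1$, so $M$ has the kernel $e^{i\sqrt{z_0}|x|}/(4\pi|x|)$ up to exponentially small images. Thus $M\odot M$ is, up to a negligible error, the multiplier
\[
\frac1{4\pi}\int_0^\infty e^{2i\sqrt{z_0}r}\,\frac{\sin|k|r}{|k|r}\,dr=O\Big(\frac{\log N}N\Big).
\]
So all three conditions hold initially.

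Apply Lemma \ref{lem:reg} on a grid of values of $\sigma$ of mesh $\varepsilon^{10}$, and absorb the increments of the potential between grid points in $\beta_0$. This gives a stopping time, equal to $1$ w.o.p., up to which $H(\sigma)$ is $N$-regular. Let $\tau$ be the minimum of this time and the first time at which (a), (b) or (c) fails for some $\eta$. We work on $[0,\tau]$ and write $R=(H(\sigma)+N^2)^{-1}$.

\medskip\noindent\textbf{Step 1: bounds on $G$.}
By (a) or (b), $\|G^*f_x\|^2\la1/\eta_\sigma$. With \eqref{lowpass} for $r=\infty$ this gives
\begin{equation}\label{row}
\sup_a\|G_a\|^2=\|G\|^2_{2\to\infty}\la n .
\end{equation}
Put $G'=G-R=(z_\sigma+N^2)RG$. By \eqref{R1} and \eqref{R4}, for $B_0$ large,
\begin{equation}\label{theta}
\begin{gathered}
\|\Theta Gf\|\la\|Gf\|+N^{-2}\|f\|,\qquad\|\Theta G_a\|^2\la\bar n,\qquad|G'(a,b)|\la N^2,\\
\|G_a-G_b\|\le N^{-10}\quad\text{if }|a-b|\le2\varepsilon .
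\end{gathered}
\end{equation}

Let $\Lambda_\sigma=|H(\sigma)-E|+N$. By the spectral theorem, $\Lambda_\sigma^{-1}\lesssim R+L\sum\im G$, the sum being over the $\eta$ in (a). Hence $\|\Lambda_\sigma^{-1/2}f\|^2\la L[f]^2$ on $\ran\Pi$. By duality, and then by Lemma \ref{lem:ST}, \eqref{R2} and \eqref{lowpass} with $z=E$,
\begin{equation}\label{STH}
\|\Lambda^{1/2}\Pi u\|^2\la L\|\Lambda_\sigma^{1/2}u\|^2,\qquad\|u\|_4^2\la LN^{-1/2}\|\Lambda_\sigma^{1/2}u\|^2 .
\end{equation}
The spectral theorem also gives
\[
\Lambda_\sigma|G|^2\lesssim\frac{\bar n}{\eta_\sigma},\qquad\Lambda_\sigma|G|^2\lesssim N|G|^2+\Lambda_\sigma^{-1},\qquad\Lambda_\sigma|G'|^2\lesssim N|G|^2+N^2R^2+\sum\im G,
\]
where now the sum is over all $\eta\in[L^{C_0},N^2]$. Each $\im G$ has diagonal $\la N$ by \eqref{row}. So \eqref{STH} yields
\begin{gather}
\|G\|^2_{2\to4}\la LN^{-1/2}\bar n/\eta_\sigma,\qquad\|G'_a\|_4^2\la LN^{1/2}\bar n,\label{L4}\\
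\|Gf\|_4^2+\|G^*f\|_4^2\la L^2N^{-1/2}\big(n\gamma(f)+[f]^2\big)\qquad(f\in\ran\Pi).\label{L4f}
\end{gather}

\medskip\noindent\textbf{Step 2: the drift.}
We show that
\begin{equation}\label{Sigma}
\Big|\int u\,\Sigma v\Big|\la\delta\,\|\Theta u\|\|\Theta v\|,\qquad\delta=L^2(N\bar n)^{1/2}+\eta/N .
\end{equation}
Let $s(a)=\int Q(a-b)G(a,b)\,db-c'_\varepsilon-i\sqrt E/(4\pi)$. Since $G$ is symmetric,
\[
\int u(\Sigma-s)v=-2\sigma c''_\varepsilon\int uv-\frac12\iint Q(a-b)G(a,b)(u(a)-u(b))(v(a)-v(b))\,da\,db .
\]
Here $|c''_\varepsilon|\la1$, $|G(a,b)|\la|a-b|^{-1}+N^2$ and $\omega(\varepsilon)^2\lesssim\varepsilon$. By \eqref{transl}, this expression is $\la\|\Theta u\|\|\Theta v\|$.

It remains to treat multiplication by $s$. Let $\tilde G_a=\int Q(a-b)G_b\,db$. By \eqref{ito}, $s=\mathfrak m+\mathfrak e$, where
\[
\mathfrak m(a)=-\int_0^\sigma\!\!\int G_a\tilde G_a\,dV,\qquad\partial_\sigma\mathfrak e(a)=\int\tilde G_a\,\Sigma G_a .
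\]
As $c_\varepsilon'=\int Q/(4\pi|x|)+O(1)$, the initial value of $\mathfrak e$ is $i(\sqrt{z_0}-\sqrt E)/(4\pi)+O(1)=O(1+\eta/N)$.

For the martingale, note that
\[
|G_a\tilde G_a|(y)\lesssim|a-y|^{-2}e^{-cN|a-y|}+|G_a'(y)|^2+\int Q(a-b)|G'_b(y)|^2db .
\]
Averaged in $a$ at scale $1/K$, the first term has $L^2_y$ norm $\lesssim K^{1/2}$. The other two are bounded by \eqref{L4}. By \eqref{intn} and \eqref{scalar}, the smooth low-pass parts of $\mathfrak m$ satisfy
\[
\|\mathfrak m_{\le K}\|_\infty\la K^{1/2}+\delta',\qquad\delta'=L(N\bar n)^{1/2},\qquad N\le K\le1/\varepsilon .
\]
The bound with $K=1/\varepsilon$ also holds for $\mathfrak m$ itself, because the noise is mollified. By \eqref{transl}, the part of $uv$ at frequencies $\gtrsim K$ has $L^1$ norm $\lesssim\omega(1/K)\|\Theta u\|\|\Theta v\|$. For $K\ge N$ we have $\omega(1/K)\lesssim1$ and $K^{1/2}\omega(1/K)\lesssim N^{1/2}$. Summing the dyadic pieces of $\mathfrak m$ gives
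\[
\Big|\int u(\Sigma-\mathfrak e)v\Big|\la\delta'\|\Theta u\|\|\Theta v\| .
\]
Together with \eqref{theta}, this turns the equation for $\mathfrak e$ into
\begin{equation}\label{eeq}
\|\partial_\sigma\mathfrak e-(G\odot G)\mathfrak e\|_\infty\la\delta'\bar n+N^{-9}\|\mathfrak e\|_\infty .
\end{equation}
By \eqref{row}, $\|G\odot G\|_{\infty\to\infty}\la n$. If $\eta\ge LN$, then $n\le1/L$, and Gronwall's lemma gives $\|\mathfrak e\|_\infty\la\delta'+\eta/N$.

If $\eta<LN$, we use (c). Fix a large $r<\infty$. Interpolation gives $\|G\odot G\|_{r\to r}\la nL^{-2/r}$, whose integral in $\sigma$ is $o(1)$. Hence, with $S=\sup_{\sigma'\le\sigma}\|\mathfrak e\|_\infty$,
\[
\|\mathfrak e\|_r\la\ell^{3/r}(\delta'+N^{-9}S).
\]
Interpolating \eqref{row} with $\|G_a\|_{5/2}\le N^C$ gives
\[
\|(G\odot G)\mathfrak e\|_\infty\le\sup_a\|G_a\|_{2r'}^2\|\mathfrak e\|_r\la nN^{C/r}\|\mathfrak e\|_r .
\]
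Choose $r$ so that $(N^C\ell^3)^{1/r}\le L$ and integrate \eqref{eeq}. We get $S\la L(\delta'+N^{-9}S)$, so $S\la L\delta'$. This proves \eqref{Sigma}.

Observe that for $L^{C_0}\le\eta<LN$ both $\bar n/N$ and $\delta/N$ are at most $L^{-10}$, if $C_0$ is large and $\kappa$ is small.

\medskip\noindent\textbf{Step 3: condition (a) is not violated.}
Let $T=G\Pi\Lambda^{1/2}$. By (a), $\|T\|^2\le2/\eta_\sigma$. By (a) and \eqref{lowpass}, $\|T\|_{2\to\infty}^2\la N$. The martingale part of $\Lambda^{1/2}\Pi G\Pi\Lambda^{1/2}$ has coefficients $X_j=-T^{\mathsf T}(\rho_\varepsilon*e_j)T$, where $(e_j)$ is a real orthonormal basis. They are symmetric and satisfy
\[
\sum_j\|X_jg\|^2\le\int\|T^{\mathsf T}\delta_a\|^2|Tg(a)|^2da\la n\|g\|^2 .
\]
By Lemma \ref{lem:mart} this martingale has norm $\la L^{-1/2}$. By \eqref{theta} and \eqref{Sigma}, the drift has norm $\la\delta/\eta=o(1)$.

\medskip\noindent\textbf{Step 4: condition (b) is not violated.}
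Let $f\in\ran\Pi$. As long as $\gamma(f)\le100[f]^2$, the drift of $\jb{f,Gf}$ is $\la\delta[f]^2/\eta_\sigma$, with integral $\la(\delta/N)[f]^2$. The quadratic variation of its martingale part is, by \eqref{L4f},
\begin{equation}\label{QV}
\le\int_0^\sigma\|G^*f\|_4^2\|Gf\|_4^2\,d\sigma'\la L^4\,\frac{\bar n}N\,[f]^4 .
\end{equation}
So w.o.p.\ $\gamma(f)$ moves by $o(1)[f]^2$. Apply this to each $f_x$.

\medskip\noindent\textbf{Step 5: condition (c) is not violated.}
By \eqref{ito},
\[
d(G\odot G)=-2G\odot(G\,dV\,G)+2G\odot(G\Sigma G)\,d\sigma+\int Q(y)S^y(S^y)^{\mathsf T}dy\,d\sigma,
\]
where $S^y(x,a)=G(x,a)G(x,a+y)$. By \eqref{theta} and Schur's test, $\|S^y-G\odot G\|\le N^{-3}$ for $|y|\le2\varepsilon$. So the integral of the last term has norm $\lesssim n/L^2$.

The other two terms are handled by the identity
\[
\big(G\odot(GUG)\big)g(x)=\int G_x\;UG(gG_x),\qquad\text{together with}\quad\int\|gG_x\|^2dx\la n\|g\|^2 .
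\]
With $U=\Sigma$, it shows that the second term has norm $\la\delta\bar n^{1/2}n^{1/2}/\eta_\sigma\le\delta\bar nn/N$. Its integral is $\la n\delta/N$. The coefficients $X_j$ of the first term are symmetric, and by \eqref{row} and \eqref{L4},
\begin{align*}
\sum_j\|X_jg\|^2&\le4\int\|G_x\cdot G(gG_x)\|^2dx\\
&\la\sup_x\big(\|R_x\|^2\|G\|^2_{2\to\infty}+\|G'_x\|_4^2\|G\|^2_{2\to4}\big)\,n\|g\|^2\la\frac{L^2\bar n^2n^2}N\|g\|^2 .
\end{align*}
Lemma \ref{lem:mart}, applied at the times when $n$ doubles and at $\sigma=1$, bounds this martingale by $Ln(\bar n/N)^{1/2}$. All three contributions are $o(n/L)$.

The Hilbert--Schmidt hypothesis of Lemma \ref{lem:mart} holds in Step 3 because $\Pi$ has polynomial rank. In Step 5 it holds because $\sum\|X_j\|_{HS}^2\la\varepsilon^{-3}\ell^3n^3$. By continuity in $\sigma$, we conclude that w.o.p.\ $\tau=1$ and (a), (b), (c) hold throughout.
\end{proof}

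\subsection{Sums of point sources}

For $X\subset\ZZ$ and $\mathbf a\in\mathbb C^X$, put
\[
f_{\mathbf a}=\sum_{x\in X}a_xf_x,\qquad\tn{\mathbf a}^2=[f_{\mathbf a}]^2+\sum_x|a_x|^2 .
\]

\begin{proposition}\label{prop:sparse}
There are absolute $C_1,b>0$ such that, for small $\kappa$, the following holds w.o.p.\ at $\sigma=1$, for all $E\in[N^2/8,8N^2]$, all $X$ and all $\mathbf a$.
\begin{enumerate}
\item[(i)] If $L^{C_1}\le\eta\le N$ and $|X|\le\eta/L^{C_1}$, then $\gamma(f_{\mathbf a})\lesssim\tn{\mathbf a}^2$.
\item[(ii)] If $\eta\sim N^{1-b}$ and $|X|\le N^{1+b/2}$, then $\gamma(f_{\mathbf a})\lesssim LN^{b/4}\tn{\mathbf a}^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both sides change by bounded factors when $E$ changes by $1$, so we may fix $E$. Since $\gamma^{1/2}$ is a seminorm, it suffices to treat $\mathbf a$ in a $\frac12$-net of the unit sphere of $\tn\cdot$. For all $X$ with $|X|\le J$ together, these nets have at most $e^{CJ\log N}$ elements.

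(i) In Step 4 above, the drift bound holds for all $f$ on a single event. The quadratic variation \eqref{QV} is at most $L^5[f]^4/\eta$. By \eqref{scalar}, the probability that this event holds and $\gamma(f)$ reaches $100[f]^2$ is at most $4e^{-\eta/L^5}$. A union bound concludes.

(ii) Put $\nu=N^b$ and assume $L\le\nu$. Below, exponents of $\nu$ are absolute, and all bounds are uniform in $\sigma$. Since $\Lambda_\sigma|G|\lesssim\nu$, \eqref{STH} gives
\begin{equation}\label{apriori}
\|\Lambda^{1/2}\Pi Gf\|+N^{1/2}\|Gf\|+N^{1/4}\|Gf\|_4\le\nu^C[f]\qquad(f\in\ran\Pi),
\end{equation}
and likewise for $G^*$. Let $\MM$ be the martingale part of $G$. By \eqref{Sigma} and \eqref{apriori},
\begin{equation}\label{driftsmall}
|\jb{g,(G-M-\MM)f}|\le\nu^CN^{-1/2}[f][g]\qquad(f,g\in\ran\Pi).
\end{equation}
Apply \eqref{scalar} with dyadic values of the quadratic variation. For all $g\in\mathcal A$ and $x\in\ZZ$ we get
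\begin{equation}\label{gx}
|\jb{g,\MM f_x}|^2\la N^{-10}+\int_0^1\!\!\int|G^*g|^2|Gf_x|^2\,dy\,d\sigma .
\end{equation}

For $u=(G-M)f$, the resolvent identity gives
\[
R^0(-\Delta-z_\sigma)u=(R-R^0)\big(f+(z_\sigma+N^2)Gf\big)+(z_\sigma-z_0)R^0Mf .
\]
By \eqref{R2}, \eqref{apriori} and $\|f\|_4\lesssim N^{7/4}[f]$, its $L^4$ norm is at most $\nu^CN^{-1/4-1/8}[f]$. Now use \eqref{lowpass} for $-\Delta$, Lemma \ref{lem:ST} for $\Pi u$, and \eqref{driftsmall}. For all $f\in\ran\Pi$,
\begin{equation}\label{gain}
\|(G-M)f\|_4\le\nu^CN^{-1/4}\Big([f]^{7/8}\max_{g\in\mathcal A}|\jb{g,\MM f}|^{1/8}+N^{-1/16}[f]\Big).
\end{equation}

We apply \eqref{gain} twice. First take $f=f_x$. The right side of \eqref{gx} is at most $\nu^C/N$, so $\|(G-M)f_x\|_4^2\le\nu^CN^{-1/2-1/8}$. Also $|Mf_x(y)|\lesssim N^{-1/2}(|x-y|+1/N)^{-1}$, which gives
\[
\Big\|\sum_{x\in X}|Mf_x|^2\Big\|^2\lesssim N^{-2}\sum_{x,x'\in X}\frac1{|x-x'|+1/N}\lesssim N^{-1}|X|^{5/3}.
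\]
As $|X|\le\nu N$, it follows that $\|\sum_X|Gf_x|^2\|\le\nu^CN^{1/2-1/8}$. Sum \eqref{gx} over $X$ and use Cauchy--Schwarz and \eqref{apriori}:
\[
\sum_{x\in X}|\jb{g,\MM f_x}|^2\le\nu^CN^{-1/8},\qquad\text{hence}\qquad|\jb{g,\MM f_{\mathbf a}}|\le\nu^CN^{-1/16}\tn{\mathbf a}.
\]

Next take $f=f_{\mathbf a}$ in \eqref{gain}, and fix $b$ so small that $\nu^CN^{-1/128}\le1$. With Lemma \ref{lem:ST} for $Mf_{\mathbf a}$, we obtain
\[
\|Gf_{\mathbf a}\|_4\la N^{-1/4}\tn{\mathbf a},
\]
simultaneously for all $X$ and $\mathbf a$. The same holds for $G^*$ by complex conjugation. On this event, the quadratic variation of $\jb{f_{\mathbf a},\MM f_{\mathbf a}}$ is at most $LN^{-1}\tn{\mathbf a}^4$. By \eqref{scalar}, the probability that the event holds and this martingale exceeds $LN^{b/4}\tn{\mathbf a}^2$ is at most $4\exp(-LN^{1+b/2}/4)$. A union bound and \eqref{driftsmall} conclude.
\end{proof}

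\subsection{Proof of the Strichartz estimate}

\begin{proof}[Proof of Theorem \ref{thm:str}]
We first treat $H_\ell^\varepsilon$, on the event of Proposition \ref{prop:sparse}. Let $u(t)=e^{-itH_\ell^\varepsilon}f$, where $\|f\|=1$ and $f$ has spectral support in $[N^2/2,5N^2]$. Let $\lambda\ge N^{3/4}$ and $\eta\le N$. Suppose that an interval of length $1/\eta$ contains $N^{-2}$-separated times $t_1,\dots,t_J$ with $\|Pu(t_j)\|_\infty\ge2\lambda$. Choose $x_j\in\ZZ$ with $|Pu(t_j,x_j)|\ge\lambda$. We claim that if $\gamma(f_{\mathbf a})\lesssim\Gamma\tn{\mathbf a}^2$ whenever $|X|\le J$, then
\begin{equation}\label{count}
J\lambda^2\la\Gamma N^3 .
\end{equation}

We may take the interval to be $[0,1/\eta]$. With $G=(H^\varepsilon_\ell-E-i\eta)^{-1}$,
\[
u(t)=\frac{e^{\eta t}}\pi\int_\R e^{-itE}\,(\im G)f\,dE,\qquad\int_\R\gamma(f)\,dE=\pi .
\]
Energies outside $I_N=[N^2/8,8N^2]$ contribute $O(\eta/N^2)$ in $L^2$, hence $O(N^{1/2})$ to $\|Pu\|_\infty$. By Cauchy--Schwarz there are bounded numbers $\theta_j$ such that
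\[
(J\lambda)^2\lesssim N\int_{I_N}\gamma(f_{\mathbf a(E)})\,dE,\qquad a_x(E)=\sum_{j:\,x_j=x}\theta_je^{it_jE}.
\]
The times are separated, so $\int_{I_N}\sum_x|a_x(E)|^2dE\lesssim N^2J$. Next choose a Schwartz function $\psi\ge\mathbf 1_{[-1,1]}$ with $\hat\psi$ compactly supported. On $\ran\Pi$,
\[
\Lambda^{-1}\lesssim\sum_ww^{-1}\psi\big((-\Delta-E)/w\big),
\]
with $w$ dyadic and $N\le w\lesssim N^2$. Integrating each term over $E\in\R$ gives
\[
\int_{I_N}[f_{\mathbf a(E)}]^2dE\la\sum_{|t_j-t_k|\lesssim1/N}|\jb{f_{x_j},e^{i(t_j-t_k)\Delta}f_{x_k}}|\lesssim\sum_{j,k}N^2\jb{N^2(t_j-t_k)}^{-3/2}\lesssim N^2J,
\]
by the free dispersive estimate, which holds on the torus for times $\lesssim1/N$. This proves \eqref{count}.

Let $m(\lambda)$ be the measure of the set of $t\in[0,1]$ with $\|Pu(t)\|_\infty\ge2\lambda$. If $J$ is so large that \eqref{count} fails, then $m(\lambda)\lesssim\eta JN^{-2}$.

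Use Proposition \ref{prop:sparse}(i) with $\eta\sim L^{C_1+1}N^3/\lambda^2$ and $J=\lfloor\eta/L^{C_1}\rfloor$. Only $\lambda\lesssim N^{3/2}$ matters, so $\eta\ge L^{C_1}$. We get
\[
m(\lambda)\lesssim L^C(N/\lambda)^4,
\]
a bound which is trivial when this $\eta$ exceeds $N$. Use (ii) with $J=\lfloor N^{1+b/2}\rfloor$. Then \eqref{count} reads $\lambda^2\la LN^{2-b/4}$, so
\[
m(N^{1-b/10})\lesssim N^{-b/2}.
\]
Integrating the two bounds,
\[
\|Pu\|^p_{L^p([0,1];L^\infty)}\lesssim N^p\big(N^{-pb/10}+L^CN^{-\frac b2(1-\frac p4)}\big).
\]
For $\kappa$ small in terms of $p$, this is at most $N^{p(1-2c)}$ for some $c>0$.

We pass to $H_\ell$. Let $\phi$ be smooth, equal to $1$ on $[1,4]$ and supported in $[\frac12,5]$. For $|t|\le1$, $e^{-itH}\phi(H/N^2)$ is a smooth function of $(H+N^2)^{-1}$ with operator Lipschitz constant at most $N^C$. By \eqref{rate} with $B_0$ large, the bound on $Pu$ carries over to $H_\ell$.

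Finally, let $S_N<\infty$ be the best constant in the estimate of the theorem. Write $(1-P)u=(1-P)R(H_\ell+N^2)u$ and use \eqref{R3}. This gives $S_N\le CN^{1-2c}+\frac16S_N$. All this holds w.o.p., and Borel--Cantelli concludes.
\end{proof}

\section{Stochastic NLS in the full space}\label{sec:nls}

We now fix a realization of the noise for which Theorems \ref{thm:form} and \ref{thm:str} hold, the latter for all rational $p$. We also require that for every $B$, the operator $H_\ell$ is $N$-regular for all large $N$ and $\ell\le N^B$. Constants may depend on the realization. Write $F(u)=|u|^pu$ and
\[
\mathsf E(u)=\frac12h(u)+\frac1{p+2}\int|u|^{p+2}.
\]
By \eqref{formbound}, $h$ defines a bounded operator $H:\DD_\mu\to\DD_\mu^*$, and $F:\DD_\mu\to\DD_\mu^*$ is continuous.

\begin{definition}
An \emph{energy solution} on an interval $I$ is a function $u\in C(I;L^2)\cap L^\infty_{\rm loc}(I;\DD_\mu)$ which satisfies \eqref{nls} in $\DD_\mu^*$, in the sense of distributions in time.
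\end{definition}

\begin{theorem}\label{main}
Almost surely, the following holds for all $0<p<4$, $0<\mu<1$ and $u_0\in\DD_\mu$.
\begin{enumerate}
\item Equation \eqref{nls} has a solution
\[
u\in C(\R;\DD_\mu)\cap C^1(\R;\DD_\mu^*),\qquad u(0)=u_0 .
\]
It conserves $\|u\|$ and $\mathsf E(u)$, and lies in $L^q_{\rm loc}(\R;L^\infty(\R^3))$ for all $q<4$.
\item It is the only energy solution with datum $u_0$ on any interval containing $0$. The map $u_0\mapsto u$ is continuous from $\DD_\mu$ to $C([-T,T];\DD_\mu)$. On bounded subsets of $\DD_\mu$ it is Lipschitz from $L^2$ to $C([-T,T];L^2)$.
\item Let $u_0^\varepsilon$ be bounded in $\DD_\mu^\varepsilon$ and converge to $u_0$ in $L^2$ as $\varepsilon=2^{-j}\to0$. The equation with $H^\varepsilon$ in place of $H$ has a global energy solution $u^\varepsilon$ with datum $u_0^\varepsilon$ whose energy never exceeds its initial value. Any such solutions converge to $u$ in $C([-T,T];L^2)$, for every $T$.
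\item If $u_0\in L^\infty$ and $Hu_0\in L^2$, then $\partial_tu\in L^\infty_{\rm loc}(\R;L^2)$.
\end{enumerate}
\end{theorem}

Data as in item 3 always exist. One takes $e^{W^\varepsilon-W}u_0$ for compactly supported $u_0$, and argues by density in general. For the cubic equation, item 4 gives $Hu\in L^\infty_{\rm loc}(\R;L^2)$, the counterpart on $\R^3$ of the domain solutions of \cite{U}.

\subsection{A priori bound for energy solutions}

\begin{proposition}\label{prop:bound}
Let $3\le q<4$ and $p\le q$. If $u$ is an energy solution on a compact interval $I$ with $|I|\le1$, then $\|u\|_{L^q(I;L^\infty)}$ is bounded in terms of $\|u\|_{L^\infty(I;\DD_\mu)}$.
\end{proposition}

The subdivision of time below is in the spirit of \cite{BGT,KT}.

\begin{proof}
We only use $F(0)=0$ and $|F(z)-F(z')|\lesssim(1+|z|^q+|z'|^q)|z-z'|$. Since $u$ is bounded in $\DD_\mu$ and Lipschitz in $\DD_\mu^*$, it is $\frac12$-H\"older in $L^2$.

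\medskip\noindent\textbf{Step 1: localization.}
Fix an integer $B\ge10/\mu$. Let $\chi_N=\chi(\cdot/N^B)$, where $\chi$ is smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. With $\ell=32N^B$, define
\[
u^N=\chi_N\,N^2(H_\ell+N^2)^{-1}g,\qquad g=\chi_Nu .
\]
The operator $H_\ell$ is regular at the scale of any positive power of $N$. So its negative part has norm $\la1$, and $\||H_\ell|^{1/2}g\|\la1$. Also $\|(1-\chi_N^2)u\|\lesssim N^{-10}$. Together with \eqref{R1}, this gives, uniformly in time,
\begin{equation}\label{uN}
\|u-u^N\|\la N^{-1},\quad\|u^N\|_6\lesssim1,\quad\|u^N\|_\infty\lesssim N^{1/2},\quad\|u^N(t)-u^N(t')\|\lesssim|t-t'|^{1/2}.
\end{equation}

The commutator $[H,\chi_N]=-2\nabla\chi_N\cdot D-\Delta\chi_N$ has coefficients $O(N^{-B})$. Let $R$ and $\tilde R$ be the resolvents at $-4N^2$ on the tori used for $u^N$ and $u^{2N}$. Then $\tilde R\chi_N-\chi_NR=-\tilde R[H,\chi_N]R$ is $O(N^{-B})$ from $L^2$ to $L^\infty$. Replacing $\chi_{2N}u$ by $\chi_Ng$ in $u^{2N}$, we find
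\begin{equation}\label{tele}
u^{2N}-u^N=\chi_N\psi(H_\ell/N^2)g+O_{L^\infty}(N^{-1}),\qquad\psi(\lambda)=\frac{3\lambda}{(\lambda+1)(\lambda+4)}.
\end{equation}
On the torus, $g$ solves $(i\partial_t-H_\ell)g=\chi_NF(u)+O_{L^2}(N^{-B})$.

\medskip\noindent\textbf{Step 2: improving the exponent.}
Consider the statement
\begin{equation}\label{Bs}
\|u^{2N}-u^N\|_{L^q_tL^\infty_x}\lesssim N^s\quad\text{for all large }N .
\end{equation}
It holds for $s=\frac12$ by \eqref{uN}. If it holds for some $s<0$, summation proves the proposition. Let $c$ be given by Theorem \ref{thm:str} for the exponent $q$, decreased so that $c\le\min(\frac14,\frac{4-q}2)$. It suffices to show that \eqref{Bs} for some $s\in(0,\frac12]$ implies \eqref{Bs} for $s-c/2$.

In \eqref{tele}, the spectrum below $CN$ contributes $\lesssim N^{-1}N^{3/4}$ in $L^\infty$, and the spectrum above $N^4$ contributes $\la N^{3/2}N^{-2}$. The rest is a sum, over $N^{1/2}\le K\le N^2$, of terms
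\[
\min(K/N,N/K)^2\,\Psi g,\qquad\Psi=\psi_K(H_\ell),
\]
where the $\psi_K$ are uniformly bounded and supported in $[K^2,4K^2]$. So it is enough to prove
\begin{equation}\label{goal}
\|\Psi g\|_{L^q_tL^\infty_x}\la K^{s-c}.
\end{equation}

By \eqref{Bs}, $\|u^K\|_{L^q_tL^\infty_x}\lesssim K^s$. Extend $u^K$ to all times by reflection, and let $F^\flat(t)$ be the average of $F(u^K)$ over $[t,t+K^{-2}]$. The H\"older bound in \eqref{uN} gives
\[
\|F(u^K)-F^\flat\|_{L^1_tL^2_x}+K^{-2}\|\partial_tF^\flat\|_{L^1_tL^2_x}\lesssim K^{qs-1}.
\]
Moreover
\[
|F(u)-F(u^K)|\lesssim(1+|u^K|^q)|u-u^K|+|u-u^K|^{q+1}.
\]
The first term is $\la K^{qs-1}$ in $L^1_tL^2_x$. For the second, write $u-u^K$ as a telescoping sum, and apply $\|v\|_{q+1}^{q+1}\le\|v\|^2\|v\|_\infty^{q-1}$ to each term. Since $(q-1)s<2$, the sum converges and
\[
\big\||u-u^K|^{q+1}\big\|_{L^{q'}_tL^1_x}\la K^{(q-1)s-2}.
\]

We remove $F^\flat$ by an elliptic correction. Put $y^\flat=H_\ell^{-1}\Psi(\chi_NF^\flat)$. By \eqref{uN},
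\[
\|F(u^K)\|\lesssim1+\|u^K\|_\infty^{q-2}\lesssim1+K^{(q-3)/2}\|u^K\|_\infty .
\]
As $\|\Psi\|_{2\to\infty}\lesssim K^{3/2}$, it follows that
\[
\|y^\flat\|_{L^\infty_tL^2_x}\lesssim K^{-1},\qquad\|y^\flat\|_{L^q_tL^\infty_x}\lesssim K^{s-(4-q)/2}.
\]
The function $y=\Psi g+y^\flat$ therefore satisfies $\|y\|_{L^\infty_tL^2_x}\la K^{-1}$ and
\[
(i\partial_t-H_\ell)y=\Psi(F_1+F_2),\qquad\|F_1\|_{L^1_tL^2_x}\la K^{qs-1},\qquad\|F_2\|_{L^{q'}_tL^1_x}\la K^{(q-1)s-2}.
\]
Since $(q-1)q'=q$, we can cut $I$ into $\la K^{qs}$ intervals $J$ on which these two norms are at most $K^{-1}$ and $K^{-2}$, respectively. Theorem \ref{thm:str}, its dual and the Christ--Kiselev lemma \cite{CK}, which applies because $q'<q$, give
\[
\|y\|_{L^q(J;L^\infty)}\lesssim K^{1-c}\big(\|y\|_{L^\infty_tL^2_x}+\|F_1\|_{L^1(J;L^2)}+K\|F_2\|_{L^{q'}(J;L^1)}\big)\la K^{-c}.
\]
Summing the $q$-th powers over $J$ proves \eqref{goal}.
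\end{proof}

\subsection{Existence, uniqueness and convergence}

The compactness argument and the propagation of the weight follow \cite{DM,U,MZ}.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Uniqueness.} Let $u,\tilde u$ be energy solutions. Pairing the difference of the equations with $u-\tilde u$ gives
\begin{equation}\label{gron}
\Big|\frac d{dt}\|u-\tilde u\|^2\Big|\lesssim(\|u\|_\infty^p+\|\tilde u\|_\infty^p)\|u-\tilde u\|^2 .
\end{equation}
Proposition \ref{prop:bound} and Gronwall's lemma give uniqueness. They also give the Lipschitz bound in $L^2$ for solutions bounded in $\DD_\mu$.

\emph{Bounds in $\DD_\mu$.} For a bounded real Lipschitz function $m$, pairing the equation with $mu$ gives
\begin{equation}\label{flux}
\frac d{dt}\int m|u|^2=2\im\int\bar u\,\nabla m\cdot Du .
\end{equation}
In particular the mass is conserved. By truncation, \eqref{flux} extends to $m=\jb x^{2\mu}$. Suppose $\mathsf E(u(t))\le\mathsf E(u_0)$ and put $Y(t)=\|\jb x^\mu u(t)\|^2$. Then \eqref{formbound} gives $\|Du\|^2\lesssim|\mathsf E(u_0)|+Y$, and \eqref{flux} gives $|Y'|\lesssim Y+\|Du\|^2$. So $\|u(t)\|_{\DD_\mu}$ is bounded on $[-T,T]$ in terms of $T$ and $\|u_0\|_{\DD_\mu}$. The same argument applies to the regularized equations, uniformly in $\varepsilon$.

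\emph{Existence.} The space $\DD_\mu$ embeds compactly in $L^{p+2}$, and in $\jb x^{-\mu'}L^2$ for $\mu'<\mu$. Since $\theta$ is arbitrary in \eqref{formbound}, the functional $\mathsf E(u)-\frac12\|Du\|^2$ is weakly sequentially continuous on $\DD_\mu$.

Approximate $u_0$ in $\DD_\mu$ by functions supported in balls $B_k$. Galerkin approximation with the eigenfunctions of $h$ on $e^WH^1_0(B_k)$ gives a global weak solution of the Dirichlet problem whose energy does not exceed its initial value. The preceding bounds apply to it, uniformly in $k$. A subsequence converges in $C([-T,T];L^2)$, for all $T$, to an energy solution with $\mathsf E(u(t))\le\mathsf E(u_0)$. The same construction works for $\varepsilon>0$.

\emph{Conservation and continuity.} Solve backwards from $u(t)$. By uniqueness we recover $u$, so $\mathsf E(u_0)\le\mathsf E(u(t))$ and the energy is conserved.

Let $u_{0,k}\to u_0$ in $\DD_\mu$ and $t_k\to t$. By \eqref{gron}, $u_k(t_k)\to u(t)$ in $L^2$, hence weakly in $\DD_\mu$. Conservation of energy gives $\|Du_k(t_k)\|\to\|Du(t)\|$. As $2\mu-1<\mu$, we can pass to the limit in \eqref{flux} with $m=\jb x^{2\mu}$, so the weighted norms converge too. Thus $u_k(t_k)\to u(t)$ in $\DD_\mu$. This completes items 1 and 2.

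\emph{Convergence.} The $u^\varepsilon$ are bounded in $L^\infty([-T,T];\DD^\varepsilon_\mu)$ and uniformly $\frac12$-H\"older in $L^2$. By Theorem \ref{thm:form}, the functions $e^{-W^\varepsilon}u^\varepsilon$ are bounded in $H^1_{\rm loc}$, so $(u^\varepsilon)$ is precompact in $C([-T,T];L^2)$. Test the equation with $e^{W^\varepsilon}v$, $v\in C_c^\infty$, and pass to the limit in \eqref{form}. Every limit point is an energy solution with datum $u_0$, and therefore equals $u$.

\emph{Item 4.} The constant function $u_0$ solves \eqref{nls} up to the error $Hu_0+F(u_0)\in L^2$. As in \eqref{gron}, this gives $\|u(\tau)-u_0\|\lesssim|\tau|$ for $|\tau|\le1$. Applying \eqref{gron} to $u$ and $u(\cdot+\tau)$ shows that $u$ is locally Lipschitz in $L^2$.
\end{proof}

\appendix
\section{Appendix}

\subsection{The enhanced noise}

The following objects are constructed in \cite{GUZ}. We recall the computation to record the rate and the dependence on $\ell$. Set
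\begin{gather*}
\Xi^\varepsilon=\big(\xi_\varepsilon,\ |\nabla W_1|^2-c'_\varepsilon,\ \nabla W_1\cdot\nabla W_2,\ |\nabla W_2|^2+2\nabla W_1\circ\nabla W_3-c_\varepsilon''\big),\\
\mathcal X_\zeta=\CC^{-3/2-\zeta}\times\CC^{-1-\zeta}\times\CC^{-1/2-\zeta}\times\CC^{-\zeta}\quad\text{on }\T_\ell .
\end{gather*}

\begin{lemma}\label{lem:chaos}
We have $|c_\varepsilon''|\lesssim\log^2(1/\varepsilon)$. There is $\Xi$ such that, for $0<\zeta\le1/100$ and all large $q$,
\[
\|\Xi\|_{L^q(\Omega;\mathcal X_\zeta)}\lesssim\ell^{3/q},\qquad\|\Xi^\varepsilon-\Xi\|_{L^q(\Omega;\mathcal X_\zeta)}\lesssim\ell^{3/q}\varepsilon^{\zeta/10}.
\]
\end{lemma}

\begin{proof}
The fields are stationary, centered, and lie in finitely many Wiener chaoses. By hypercontractivity and Besov embedding, it suffices to bound their spectral densities by $1$, $\jb k^{-1}$, $\jb k^{-2+}$ and $\jb k^{-3+}$. Here $+$ denotes an arbitrarily small loss, and integrals stand for normalized lattice sums. The symbol $a(k)$ of $\nabla\mathcal K$ is odd, with $|a|\lesssim\jb k^{-1}$ and $|\nabla a|\lesssim\jb k^{-2}$.

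For a Wick product, the spectral density is bounded by a constant times the convolution of the densities. Thus $|\nabla W_1|^2-c'_\varepsilon$ has density $\lesssim\jb k^{-1}$, and $\nabla W_2$ has density $\lesssim\jb k^{-3}$. The third chaos of $\nabla W_1\cdot\nabla W_2$ has density $\lesssim\jb k^{-2+}$. Its first chaos has, up to a constant, the kernel $\hat\rho(\varepsilon k)\,a(k)\cdot I(k)$, where
\[
I(k)=\int\big(a(l)\cdot a(l+k)\big)\,a(l)\,\hat\rho(\varepsilon l)^2dl .
\]
By parity we may replace $a(l+k)$ by $a(l+k)-a(l)$, so $|I(k)|\lesssim\log(2+|k|)$. Hence $\nabla W_3$ has density $\lesssim\jb k^{-4+}$. The bound on $c''_\varepsilon$ also follows.

In the last component, the Wick products have density $\lesssim\jb k^{-3+}$. For $\nabla W_1\circ\nabla W_3$ this uses that both frequencies are comparable and $\gtrsim|k|$. Three types of contraction remain.

The contraction of the outer $\nabla W_1$ with the factor $\nabla W_1$ in $W_3$ equals $\nabla W_2$ times a multiplier like $I$. The resonant cutoff in it is $1$ for $|l|\gg\jb k$, so the logarithmic bound persists. The contraction of the outer $\nabla W_1$ with a factor inside $W_2$, and the contraction in $|\nabla W_2|^2$, have kernels bounded by $\jb{k_1}^{-1}\jb{k_2}^{-1}$ times, respectively,
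\[
\int_{\jb l\gtrsim\jb{k_1+k_2}}\jb l^{-3}\jb{l+k_1}^{-1}dl\qquad\text{and}\qquad\int\jb l^{-2}\jb{l+k_1}^{-1}\jb{l-k_2}^{-1}dl .
\]
Both kernels are $\lesssim\jb{k_1}^{-3/2+}\jb{k_2}^{-3/2+}$, which gives the density $\jb k^{-3+}$.

All these integrals converge with a power to spare. Inserting $|\hat\rho(\varepsilon k)-1|\lesssim(\varepsilon|k|)^{\zeta/10}$ for one frequency at a time gives the rate.
\end{proof}

\subsection{The refined Stein--Tomas inequality}\label{app:ST}

Lemma \ref{lem:ST} is a variant of the inequalities in \cite{MVV,FLS}, and we use the same Whitney decomposition. We need Tao's bilinear restriction theorem \cite{T}, rescaled as in \cite{TVV}. If $g,g'$ are supported on caps of the unit sphere of $\R^3$ whose diameters and distance are $\sim\alpha$, within a small fixed cap, then
\begin{equation}\label{tao}
\|\widehat{g\,dS}\;\widehat{g'dS}\|_{L^q(\R^3)}\lesssim\alpha^{2-4/q}\|g\|_{L^2(S^2)}\|g'\|_{L^2(S^2)},\qquad q>\tfrac53 .
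\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:ST}]
Split the frequencies into $O(\log N)$ shells $\Lambda\sim Nw$, $1\le w\lesssim N$, and each shell into boundedly many small sectors. It suffices to treat one piece $u$. Rescale frequencies by $1/w$.

Suppose $w\ll N$. The spectrum then lies within $O(1)$ of a piece of a sphere of radius $r\sim N/w$, which is a graph over a plane. For a dyadic square $\tau$ of side $\alpha r$ in this plane, with $r^{-1/2}\lesssim\alpha\lesssim1$, let $u_\tau$ be the part of $u$ with frequencies over $\tau$. Put
\[
m=\max_\tau(\alpha r)^{-1}\|u_\tau\|_\infty\lesssim\|u\| .
\]
Foliate the shell by translates of the sphere and apply \eqref{tao} with Minkowski's inequality. For squares $\tau,\tau'$ of side $\alpha r$ at distance $\sim\alpha r$, this gives
\[
\|u_\tau u_{\tau'}\|_{7/4}\lesssim(r/\alpha)^{2/7}\|u_\tau\|\|u_{\tau'}\| .
\]
On the torus, one first multiplies by a band-limited bump adapted to a fundamental domain. Interpolating with $\|u_\tau u_{\tau'}\|_\infty\le(\alpha rm)^2$, we get
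\[
\|u_\tau u_{\tau'}\|\lesssim r^{1/2}(\|u_\tau\|\|u_{\tau'}\|)^{7/8}m^{1/4}.
\]
For neighbouring squares with $\alpha\sim r^{-1/2}$, the same bound follows from H\"older's and Bernstein's inequalities.

Write $u^2$ as a Whitney sum of such products. At each of the $O(\log N)$ scales their Fourier supports have bounded overlap. Hence
\[
\|u\|_4\la r^{1/4}\|u\|^{7/8}m^{1/8}.
\]
If $w\sim N$, this holds with $m=\|u\|_\infty$ by H\"older's and Bernstein's inequalities.

Undoing the scaling turns $r^{1/4}$ into $N^{-1/4}(Nw)^{1/2}$. Take for $\mathcal A$ the projections of the $\delta_x$, $x\in\ZZ$, onto the frequency sets used above, normalized by $[g]=1$. Then $(Nw)^{1/2}m\lesssim\max_{\mathcal A}|\jb{g,u}|$ and $(Nw)^{1/2}\|u\|\lesssim\|\Lambda^{1/2}u\|$.
\end{proof}

\subsection{Martingale inequalities}

A continuous complex martingale $\MM$ starting at $0$, with total quadratic variation $\jb\MM$, satisfies
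\begin{equation}\label{scalar}
\mathbb P\big(\sup|\MM|\ge s,\ \jb\MM\le v\big)\le4e^{-s^2/(4v)}.
\end{equation}
We also use the following standard form of the noncommutative Khintchine inequality.

\begin{lemma}\label{lem:mart}
Let $d\MM=\sum_jX_j\,d\beta_j$ and $\MM_0=0$, with independent real Brownian motions $\beta_j$ and adapted operators $X_j$. Suppose that, for a nonrandom function $v$ and a fixed $C$,
\[
\Big\|\sum X_j^*X_j\Big\|+\Big\|\sum X_jX_j^*\Big\|\le v(\sigma),\qquad\sum\|X_j\|^2_{HS}\le N^Cv(\sigma).
\]
Then $\sup_{[0,\sigma]}\|\MM\|^2\la\int_0^\sigma v$.
\end{lemma}

\begin{proof}
Passing to the self-adjoint dilation, we may assume $X_j=X_j^*$. Let $y=\mathbb E\operatorname{Tr}\MM^{2k}$. By It\^o's formula and H\"older's inequality,
\[
y'\le2k^2\,\mathbb E\operatorname{Tr}\Big(\MM^{2k-2}\sum X_j^2\Big)\lesssim k^2y^{1-1/k}N^{C/k}v .
\]
Hence $y^{1/k}\lesssim kN^{C/k}\int_0^\sigma v$. Apply Doob's inequality with $k$ large.
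\end{proof}

\begin{thebibliography}{99}
\bibitem{BDH1} A. Black, R. Drogin, F. Hern\'andez, \emph{Tail bounds for the Dyson series of random Schr\"odinger equations}, arXiv:2502.02566.
\bibitem{BDH2} A. Black, R. Drogin, F. Hern\'andez, \emph{Self-consistent equations and quantum diffusion for the Anderson model}, preprint (2025).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{DLTV} A. Debussche, R. Liu, N. Tzvetkov, N. Visciglia, \emph{Global well-posedness of the 2D nonlinear Schr\"odinger equation with multiplicative spatial white noise on the full space}, arXiv:2301.10825.
\bibitem{DM} A. Debussche, J. Martin, \emph{Solution to the stochastic Schr\"odinger equation on the full space}, Nonlinearity 32 (2019).
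\bibitem{DW} A. Debussche, H. Weber, \emph{The Schr\"odinger equation with spatial white noise potential}, Electron. J. Probab. 23 (2018).
\bibitem{DJZ} F. C. De Vecchi, X. Ji, I. Zachhuber, \emph{Stochastic Hartree NLS in 3d coming from a many-body quantum system with white noise potential}, arXiv:2505.01157.
\bibitem{FLS} R. L. Frank, E. H. Lieb, J. Sabin, \emph{Maximizers for the Stein--Tomas inequality}, Geom. Funct. Anal. 26 (2016).
\bibitem{GIP} M. Gubinelli, P. Imkeller, N. Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi 3 (2015).
\bibitem{GUZ} M. Gubinelli, B. Ugurcan, I. Zachhuber, \emph{Semilinear evolution equations for the Anderson Hamiltonian in two and three dimensions}, Stoch. Partial Differ. Equ. Anal. Comput. 8 (2020).
\bibitem{HL} M. Hairer, C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. 20 (2015).
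\bibitem{HsL} Y.-S. Hsu, C. Labb\'e, \emph{Construction and spectrum of the Anderson Hamiltonian with white noise potential on $\R^2$ and $\R^3$}, arXiv:2401.17900.
\bibitem{KT} H. Koch, N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003).
\bibitem{MZ} A. Mouzard, I. Zachhuber, \emph{Nonlinear Schr\"odinger equations with spatial white noise potential on full space for $d\le3$}, arXiv:2604.15226.
\bibitem{MVV} A. Moyua, A. Vargas, L. Vega, \emph{Restriction theorems and maximal operators related to oscillatory integrals in $\R^3$}, Duke Math. J. 96 (1999).
\bibitem{vSW} P. von Soosten, S. Warzel, \emph{Random characteristics for Wigner matrices}, Electron. Commun. Probab. 24 (2019).
\bibitem{St} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965).
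\bibitem{T} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003).
\bibitem{TVV} T. Tao, A. Vargas, L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).
\bibitem{U} B. E. Ugurcan, \emph{Anderson Hamiltonian and associated nonlinear stochastic wave and Schr\"odinger equations in the full space}, arXiv:2208.09352.
\bibitem{YY} H.-T. Yau, J. Yin, \emph{Delocalization of one-dimensional random band matrices}, preprint (2025).
\bibitem{Z} I. Zachhuber, \emph{Strichartz estimates and low-regularity solutions to multiplicative stochastic NLS}, arXiv:1911.01982.
\end{thebibliography}
\end{document}
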